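\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{The Ma\~n\'e--Bochi phenomenon for H\"older cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lyapunov exponent of a continuous $\SL_2(\R)$-cocycle can be destroyed by a uniformly small perturbation unless the cocycle is uniformly hyperbolic. In the H\"older topologies over a hyperbolic base, such behaviour has been known only for certain diagonal cocycles. In this article we show that it is the rule above the fibre bunching threshold. Over a subshift of finite type or an Anosov diffeomorphism with expansion rate $\chi$, every little $\alpha$-H\"older cocycle which is not uniformly hyperbolic and has exponent greater than $\alpha\chi/2$ is a $C^\alpha$-limit of cocycles whose exponents tend to zero. The constant is optimal. As applications we obtain an open and dense dichotomy, which answers a question of Butler for the little H\"older spaces, and we find the critical H\"older exponent for the stability of an irreducible random matrix product. We also show that the dichotomy fails in the full H\"older space.
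\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $T$ be a homeomorphism of a compact metric space $X$, and let $\mu$ be an ergodic invariant probability measure. By a \emph{cocycle} we mean a continuous map $A\colon X\to\SL_2(\R)$. We write $A^n(x):=A(T^{n-1}x)\cdots A(x)$ and $A^{-n}(x):=A^n(T^{-n}x)^{-1}$. The \emph{Lyapunov exponent} of $A$ is the quantity
\begin{equation}\label{eq:L}
L(A):=\lim_{n\to\infty}\frac1n\int\log\|A^n\|\,d\mu=\inf_{n\ge1}\frac1n\int\log\|A^n\|\,d\mu .
\end{equation}
The second expression shows that $L$ is upper semi-continuous. The cocycle is \emph{uniformly hyperbolic} if $\inf_x\|A^n(x)\|$ grows exponentially with $n$; such cocycles form an open set on which $L$ is continuous. Following a programme of R.~Ma\~n\'e, J.~Bochi \cite{Bo} proved that if $\mu$ is non-atomic and fully supported then every other cocycle is a uniform limit of cocycles with zero exponent.

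When $T$ is hyperbolic and perturbations are measured in a H\"older norm, most known results point the other way. M.~Viana \cite{Vi} showed that the exponent is positive on an open and dense set. L.~Backes, A.~Brown and C.~Butler \cite{BBB} showed that it is continuous on the open set of \emph{fibre bunched} cocycles, those which distort angles slowly compared with the expansion of $T$. Outside that set much less is understood, and Butler \cite[\S1]{Bu1} has asked what the generic behaviour is there. The examples of discontinuity in the literature known to us \cite{BV,Bu1,MS} all concern diagonal cocycles over a Bernoulli shift.

The purpose of this article is to show that these examples are instances of a general law, for which neither an invariant splitting nor local constancy is needed.

\subsection{Initial observations}

We work throughout in the following setting.

\begin{definition}
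We call $(X,T,\mu)$ a \emph{hyperbolic system with rate $\chi$} if $\mu$ is the equilibrium state of a H\"older potential and one of the following holds:
\begin{enumerate}[(a)]
\item $T$ is a topologically mixing two-sided subshift of finite type with more than one point, and $d(x,y)=\exp(-\chi\min\{|i|\colon x_i\ne y_i\})$;
\item $T$ is a topologically mixing $C^2$ Anosov diffeomorphism of a closed connected Riemannian manifold, and $\chi=\lim_{n\to\infty}\frac1n\log\max_{x,\pm}\|DT^{\pm n}(x)\|$.
\end{enumerate}
\end{definition}

In either case, for each $\chi'>\chi$ there is a constant $C$ such that
\begin{equation}\label{eq:expansion}
d(T^jx,T^jy)\le Ce^{\chi'|j|}d(x,y)\qquad\text{for all }x,y\in X,\ j\in\Z .
\end{equation}

For $0<\alpha<1$ let $C^\alpha$ denote the space of $\alpha$-H\"older cocycles, with the distance given by the norm
\[
\|A\|_\alpha:=\sup_x\|A(x)\|+\sup_{x\ne y}\frac{\|A(x)-A(y)\|}{d(x,y)^\alpha}.
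\]
The closure of the Lipschitz cocycles in $C^\alpha$ is the \emph{little H\"older space}, which we denote by $\cH^\alpha$. It contains $C^\beta$ for every $\beta>\alpha$. We shall often use the \emph{interpolation principle}: if a sequence of functions tends to zero uniformly and has bounded $\beta$-H\"older constants for some $\beta\in(\alpha,1]$, then it tends to zero in the norm $\|\cdot\|_\alpha$. Over a subshift the two spaces depend only on the product $\alpha\chi$, so the requirement $\alpha<1$ costs nothing there.

Over a subshift, $A$ is fibre bunched if $\sup_x\|A^n(x)\|^2<e^{\alpha\chi n}$ for some $n\geq1$. It is \emph{non-uniformly fibre bunched} if the weaker inequality $2L(A)<\alpha\chi$ holds.

\begin{example}\label{ex:diagonal}
Give $\{0,1\}^\Z$ the Bernoulli measure with weights $(p,1-p)$, where $\frac12<p<1$, and let $\sigma>1$. Let $A(x)$ be $\diag(\sigma,\sigma^{-1})$ if $x_0=0$ and the inverse of this matrix if $x_0=1$, so that $L(A)=(2p-1)\log\sigma$. C.~Bocker-Neto and Viana \cite{BV} proved that $L$ is discontinuous at $A$ in $C^\alpha$ when $\sigma$ is large, and E.~Mamani and R.~Saraiva \cite{MS} reduced the required size of $\sigma$. Butler \cite{Bu1} proved that the exponent can be made arbitrarily small by perturbation whenever $2L(A)>\alpha\chi$.
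\end{example}

Each of these proofs exchanges the two coordinate axes during a rare word, in the manner of O.~Knill \cite{Kn}. This is possible because the Oseledets directions are constant and are known in advance. For a general cocycle they are only measurable, and each of them depends on an infinite half of the orbit.

\subsection{The main results}

Our principal result is that Butler's inequality suffices for every cocycle in $\cH^\alpha$.

\begin{theorem}\label{th:main}
Let $(X,T,\mu)$ be a hyperbolic system with rate $\chi$, and let $0<\alpha<1$. Suppose that $A\in\cH^\alpha$ is not uniformly hyperbolic and that $2L(A)>\alpha\chi$. Then there exist $B_n\in\cH^\alpha$ such that
\[
\|B_n-A\|_\alpha\to0\qquad\text{and}\qquad L(B_n)\to0 .
\]
\end{theorem}

Together with upper semi-continuity this determines the generic behaviour.

\begin{theorem}\label{th:dichotomy}
Over a hyperbolic system with rate $\chi$ there is an open and dense subset of $\cH^\alpha$ in which every cocycle either is uniformly hyperbolic or satisfies $2L(A)\le\alpha\chi$.
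\end{theorem}

\begin{proof}
The set $\{A\in\cH^\alpha\colon 2L(A)\ge\alpha\chi\}$ is closed, so its boundary is closed and nowhere dense. By Theorem~\ref{th:main}, a cocycle for which both alternatives fail lies in that boundary.
\end{proof}

Thus, however large its matrices may be, a typical cocycle which is not uniformly hyperbolic obeys the non-strict bunching inequality on average. We also recover the continuity criterion of \cite{Bo} in all sufficiently weak H\"older topologies.

\begin{corollary}
Let $A$ be a H\"older cocycle over a hyperbolic system. For all sufficiently small $\alpha>0$, the function $L\colon C^\alpha\to\R$ is continuous at $A$ if and only if $A$ is uniformly hyperbolic or $L(A)=0$.
\end{corollary}

\begin{proof}
In those two cases $L$ is continuous at $A$ even in the uniform topology. Otherwise Theorem~\ref{th:main} applies as soon as $\alpha$ is smaller than both $2L(A)/\chi$ and a H\"older exponent of $A$.
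\end{proof}

For random matrix products the threshold in Theorem~\ref{th:main} is exact. C.~Freijo and K.~Marin \cite[Theorem B]{FM} have proved that a locally constant, irreducible, non-uniformly fibre bunched cocycle is a point of continuity of $L$ in $C^\alpha$. Their theorem gives the first case of the following formula, and ours gives the second.

\begin{corollary}\label{co:random}
Let $\mu$ be a fully supported Bernoulli measure on $\{1,\dots,k\}^\Z$. Let $A(x):=A_{x_0}$, where $A_1,\dots,A_k\in\SL_2(\R)$ have no common invariant line, and suppose that $A$ is not uniformly hyperbolic. Then in $C^\alpha$
\[
\liminf_{B\to A}L(B)=\begin{cases}L(A)&\text{if }\alpha\chi>2L(A),\\ 0&\text{if }\alpha\chi<2L(A).\end{cases}
\]
\end{corollary}

For example, one may take $\diag(2,\frac12)$ and the rotation through one radian; here $L(A)>0$ by Furstenberg's theorem. The rotation prevents uniform hyperbolicity on a neighbourhood of $A$. By choosing $\alpha\chi$ slightly larger than $2L(A)$ we see that the factor $2$ in Theorems~\ref{th:main} and~\ref{th:dichotomy} cannot be increased.

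\begin{remark}
The preprint \cite{Bu2} asserts that the cocycles of Corollary~\ref{co:random} are points of continuity for every $\alpha>0$. Theorem~\ref{th:main} contradicts that assertion when $\alpha\chi<2L(A)$. We make no use of \cite{Bu2}.
\end{remark}

\begin{remark}
Saraiva \cite[\S3]{Sa} considers the random product of $\diag(\sigma,\sigma^{-1})$, with probability $p$, and the identity. She records that continuity in $C^\alpha$ is unknown when this cocycle is not fibre bunched. Theorem~\ref{th:main} gives discontinuity whenever $2p\log\sigma>\alpha\chi$.
\end{remark}

Our last result explains why we work in $\cH^\alpha$. A cocycle which is as rough as the norm allows, at every scale, can resist perturbation.

\begin{theorem}\label{th:rough}
Let $\mu$ be the uniform Bernoulli measure on $\{0,1\}^\Z$, and suppose that $\alpha\chi=\log3$. For every $M>0$ there is a nonempty open subset of $C^\alpha$ on which $L>M$ and which contains no uniformly hyperbolic cocycle.
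\end{theorem}

\subsection{Relation with the lower spectral radius}

Our starting point is the mechanism by which Bochi and I.~D.~Morris \cite{BM} produce discontinuities of the lower spectral radius of a set of $2\times2$ matrices. When the set is not dominated they compose all of its elements with one small rotation. Monotonicity in the angle then forces some finite word to carry the expanding direction of a hyperbolic matrix exactly onto its contracting direction, and growth on the two sides of this word cancels.

A constant rotation is small in every H\"older norm, which makes this idea available to us. It provides a single orbit along which one vector decays in both time directions. One orbit is enough to lower an infimum over all products, but it is invisible to $\mu$. Our task is to spread the cancellation to almost all orbits. We show that the special orbit is a density point of a set on which the Oseledets directions are H\"older continuous with an exponent better than $\alpha$. The inequality $2L(A)>\alpha\chi$ enters here.

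Orbits of this kind appear in \cite{ABY}, and they are known to limit the modulus of continuity of the exponent of random products \cite{ST,BD}. The alignment of stable and unstable directions near a tangency is the device behind the quasi-periodic examples of Y.~Wang and J.~You \cite{WY}.

\subsection{Organisation of the article}

In \S\ref{se:prelim} we collect facts about hyperbolic systems and their typical orbits. The special orbit is constructed in \S\ref{se:tangency}, and it is used in \S\ref{se:destroy} to prove Theorem~\ref{th:main}. Theorem~\ref{th:rough} is proved in \S\ref{se:rough}, which can be read separately. Some questions are posed in \S\ref{se:future}.

\section{Preliminary estimates}\label{se:prelim}

We write $R_\theta$ for the anticlockwise rotation through $\theta$, and $v\wedge w$ for the determinant of a pair of vectors in $\R^2$. For $M,M'\in\SL_2(\R)$ we have
\begin{equation}\label{eq:wronskian}
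Mv\wedge M'w-v\wedge w=(M-M')v\wedge M'w .
\end{equation}

\subsection{Symbolic coding}

There are a mixing subshift of finite type $\Sigma$, a Gibbs measure $\nu$ on $\Sigma$, and a H\"older surjection $h\colon\Sigma\to X$ which intertwines the shift with $T$ and sends $\nu$ to $\mu$. If $X$ is a subshift then $h$ is the identity; otherwise it comes from a Markov partition \cite[Chapters 3 and 4]{Bow}. We denote the shift by $T$ as well, and we regard functions on $X$ as functions on $\Sigma$. For $x,y\in\Sigma$ we write $d(x,y):=d(hx,hy)$. A function on $\Sigma$ which is H\"older for this pseudometric is the same thing as a H\"older function on $X$.

The measure $\nu$ is ergodic and fully supported, and there are constants $C_0,c_0>0$ with the following properties \cite[Chapter 1]{Bow}.
\begin{enumerate}[(G1)]
\item If $E$ depends only on the coordinates $i\le a$ and $F$ only on the coordinates $i>a+g$, where $g\ge0$, then $|\nu(E\cap F)-\nu(E)\nu(F)|\le C_0e^{-c_0g}\nu(E)\nu(F)$.
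\item Every cylinder of length $m$ has measure at most $C_0e^{-c_0m}$.
\end{enumerate}

\begin{lemma}\label{le:coding}
There is an admissible word $W$ such that for each $\chi'>\chi$ there exists $c>0$ with the following property. Let $0\le a<b$, and suppose that $W$ occurs in $x\in\Sigma$ both within $(a,b]$ and within $[-b,-a)$. If $d(x,y)<ce^{-\chi'b}$ then $x_i=y_i$ for all $|i|\le a$.
\end{lemma}

\begin{proof}
For a subshift any word will do. In the Anosov case the union $\partial$ of the boundaries of the Markov rectangles is closed and nowhere dense, and $\partial=\partial^s\cup\partial^u$ with $T\partial^s\subseteq\partial^s$ and $T^{-1}\partial^u\subseteq\partial^u$ \cite[Chapter 3]{Bow}. Choose $W$ so that $h$ maps the centred cylinder of $W$ to a set at positive distance from $\partial$.

Let $U$ be the ball of radius $ce^{-\chi'b}$ about $hx$. If $c$ is small then, by \eqref{eq:expansion}, $T^jU$ misses $\partial$ for some $j>a$ and for some $j<-a$. The invariance properties of $\partial^s$ and $\partial^u$ show that $T^iU$ misses $\partial$ whenever $|i|\le a$. Being connected, $T^iU$ then lies in the interior of the rectangle labelled $x_i$, and this interior meets no other rectangle.
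\end{proof}

\subsection{Stability of typical orbits}

Given a cocycle $A$ and numbers $\lambda,C>0$, define
\[
\Lambda^\pm_C:=\bigl\{x\in\Sigma\colon\text{some unit vector $v$ has }\|A^{\pm j}(x)v\|\le Ce^{-\lambda j}\text{ for all }j\ge0\bigr\}.
\]
These sets are compact. Since determinants are equal to one, the vector $v=v^\pm(x)$ is unique up to sign, and therefore its direction is continuous on $\Lambda_C^\pm$.

\begin{lemma}\label{le:typical}
Let $A$ be a H\"older cocycle with $L(A)>\lambda>0$. Then $\nu$-almost every $x$ has the following properties.
\begin{enumerate}[(a)]
\item The quantity $\Delta_n(x):=\max_{0\le i\le j\le n}\bigl|\log\|A^{j-i}(T^ix)\|-(j-i)L(A)\bigr|$ is $o(n)$.
\item There exists $C$ such that $\Lambda_C^+$ contains every $y\in\Sigma$ with $y_i=x_i$ for all $i\ge1$.
\item For each $\kappa>0$ and all sufficiently large $n$, any complex matrices $M_j$ which satisfy $\|M_j-A(T^jx)\|\le e^{-\kappa n}$ for $0\le j<n$ also satisfy $\|M_{n-1}\cdots M_0\|\ge e^{\lambda n}$.
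\end{enumerate}
\end{lemma}

\begin{proof}
Write $L:=L(A)$ and $D:=\diag(e^L,e^{-L})$. For almost every $x$, Oseledets' theorem gives vectors $u,s$ with $u\wedge s=1$ and with exponents $L$ and $-L$ respectively. The matrix $Q_j$ with columns $e^{-jL}A^j(x)u$ and $e^{jL}A^j(x)s$ lies in $\SL_2(\R)$, and
\[
\log\|Q_j\|=o(j),\qquad Q_{j+1}^{-1}A(T^jx)Q_j=D .
\]
This proves (a).

Fix $\lambda'\in(\lambda,L)$ and narrow closed cones about the two axes. There is $\eta>0$ such that every complex matrix within $\eta$ of $D$ maps the first cone into itself and expands its vectors by at least $e^{\lambda'}$, while the inverse matrix does the same for the second cone. In the situation of (c), all of the matrices $Q_{j+1}^{-1}M_jQ_j$ are within $\eta$ of $D$ when $n$ is large. The first cone then gives $\|M_{n-1}\cdots M_0\|\ge e^{\lambda'n-o(n)}$, which proves (c).

In the situation of (b), $\|A(T^jy)-A(T^jx)\|$ decays exponentially, uniformly in $y$. So there is $j_0$, independent of $y$, such that $Q_{j+1}^{-1}A(T^jy)Q_j$ is within $\eta$ of $D$ for $j\ge j_0$. The successive preimages of the second cone at time $j_0$ are nested, and hence contain a common real unit vector. This vector is contracted by at least the factor $e^{-\lambda'}$ at each later step. Returning to the original coordinates we obtain (b).
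\end{proof}

\section{Creation of tangencies}\label{se:tangency}

Fix $\lambda>0$. We call $y\in\Sigma$ a \emph{tangency} of the cocycle $B$ if there exist a unit vector $v$ and a constant $C$ such that $\|B^j(y)v\|\le Ce^{-\lambda|j|}$ for all $j\in\Z$. A periodic point is never a tangency, since the powers of one matrix cannot contract a nonzero vector in both time directions.

\begin{definition}\label{de:prepared}
A Lipschitz cocycle $B$ is \emph{$\lambda$-prepared} if $L(B)>\lambda$ and there exist $p=T^kp\in\Sigma$ and $z\in\Sigma$, with $z_i=p_i$ for all large $|i|$, such that:
\begin{enumerate}[(P1)]
\item the spectral radius of $B^k(p)$ exceeds $e^{\lambda k}$;
\item there is $r_0$ such that $B(y)=B(T^jz)$ whenever $j\in\Z$ and $y$ agrees with $T^jz$ on $[-r_0,r_0]$;
\item $z$ is a tangency;
\item for $\nu$-almost every $x$, neither of the spliced sequences
\[
x^+:=(\ldots p_{-1}p_0\,x_1x_2\ldots),\qquad x^-:=(\ldots x_{-2}x_{-1}\,p_0p_1\ldots)
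\]
is a tangency, whenever it belongs to $\Sigma$.
\end{enumerate}
\end{definition}

This section is devoted to the following result, which needs no relation between $\lambda$ and $\alpha\chi$.

\begin{proposition}\label{pr:prepare}
Let $A\in\cH^\alpha$ be a cocycle which is not uniformly hyperbolic, and let $0<\lambda<L(A)$. Then $A$ is a limit in $\cH^\alpha$ of $\lambda$-prepared cocycles.
\end{proposition}

The delicate point is the inequality $L(B)>\lambda$, since the rotation which creates the tangency might itself lower the exponent. We shall restore the exponent by a further perturbation which vanishes near the orbit of $z$. For this we must bound the length of the non-periodic part of $z$ by a power of the reciprocal of the allowed rotation angle.

\subsection{An accessibility lemma}

The following is a quantitative counterpart of the accessibility lemmas in \cite[\S3.1]{BM} and \cite[Lemma C.2]{ABD}. We lift the action of each matrix on directions to an increasing homeomorphism of $\R$ which commutes with translation by $\pi$.

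\begin{lemma}\label{le:access}
Let $\delta>0$ be sufficiently small and let $n\ge\delta^{-3}$. Let $M_{-n},\dots,M_n\in\SL_2(\R)$, and suppose that there are vectors with $v_{j+1}=M_jv_j$, $\|v_0\|=1$ and $\|v_j\|\le3$ for $|j|\le n$. Then for every $w\ne0$ the argument of
\[
M_nR_\theta\cdots M_{-n}R_\theta w
\]
increases by at least $\pi$ as $\theta$ runs from $-\delta$ to $\delta$.
\end{lemma}

\begin{proof}
Let $I_j\subset\R$ be the interval swept out by the argument of $M_{j-1}R_\theta\cdots M_{-n}R_\theta w$. Then $I_{-n}$ is a point, and by monotonicity $I_{j+1}=M_j(I_j+[-\delta,\delta])$. Suppose that $|I_{n+1}|<\pi$. It follows that $|I_j|+2\delta<\pi$ for all $j\le n$.

For an interval $I$ of length $\ell\in(0,\pi)$, let $a$ and $b$ be vectors whose arguments are the left and right endpoints of $I$, and put
\[
f_I(v):=\frac{(a\wedge v)(v\wedge b)}{a\wedge b}=\|v\|^2\,\frac{\cos2y-\cos\ell}{2\sin\ell},
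\]
where $y$ is the angle from the midpoint of $I$ to $v$. The first formula shows that $f_{MI}(Mv)=f_I(v)$ for $M\in\SL_2(\R)$. The second shows that, with the midpoint held fixed,
\[
\frac{\partial f_I(v)}{\partial\ell}=\|v\|^2\,\frac{1-\cos2y\cos\ell}{2\sin^2\ell}\ge\frac{\|v\|^2}4 .
\]
Let $g_j$ be the value of $f_I(v_j)$ for $I=I_j+[-\delta/2,\delta/2]$, an interval whose length lies in $[\delta,\pi-\delta]$. We obtain
\[
|g_j|\le\frac2\delta\|v_j\|^2\le\frac{18}\delta,\qquad g_{j+1}-g_j\ge\frac\delta4\bigl(\|v_j\|^2+\|v_{j+1}\|^2\bigr).
\]
In particular $g_1-g_{-1}\ge\delta/2$. If $g_1\ge\delta/4$ then these inequalities give $g_{j+1}\ge(1+\delta^2/8)g_j$ for $1\le j<n$. Hence $g_n\ge\frac\delta4(1+\delta^2/8)^{n-1}>18/\delta$, which is impossible. Otherwise $g_{-1}\le-\delta/4$, and the same reasoning applied backwards gives $-g_{-n}>18/\delta$, which is again impossible.
\end{proof}

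\subsection{Two lemmas on monotone families}

The proof of the next lemma uses complex rotation angles, as in the work of M.~Herman \cite{He} and A.~Avila \cite{Av}.

\begin{lemma}\label{le:restore}
Let $A$ be a H\"older cocycle with $L(A)>\lambda>0$, and let $K,\epsilon>0$. For each small $\delta>0$ let $B_\delta$ be a cocycle and $\psi_\delta\colon X\to[0,1]$ a continuous function. Suppose that
\[
\sup\|B_\delta-A\|=O(\delta)\qquad\text{and}\qquad\mu\{\psi_\delta<\delta^K\}\to0\quad\text{as }\delta\to0 .
\]
Then for all sufficiently small $\delta$ the set $\{t\in[-\epsilon,\epsilon]\colon L(B_\delta R_{t\psi_\delta})>\lambda\}$ has positive Lebesgue measure.
\end{lemma}

\begin{proof}
Formula \eqref{eq:L} defines $F_\delta(t):=L(B_\delta R_{t\psi_\delta})$ for complex $t$. This function is a decreasing limit of continuous subharmonic functions, and on $|t|\le\epsilon$ it is bounded independently of $\delta$. So $F_\delta(i\delta)$ is at most the average of $F_\delta$ over the boundary of the upper half-disc of radius $\epsilon$, taken with respect to harmonic measure at $i\delta$. That measure is absolutely continuous, and its mass on the semicircle tends to zero with $\delta$. It therefore suffices to prove that
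\begin{equation}\label{eq:complex}
\liminf_{\delta\to0}F_\delta(i\delta)\ge L(A).
\end{equation}

Use unitary coordinates on $\mathbb{C}^2$ in which $R_t=\diag(e^{-it},e^{it})$. In these coordinates the elements of $\SL_2(\R)$ preserve $|v_1|^2-|v_2|^2$. Hence they map the cone $\cC:=\{|v_2|<|v_1|\}$ into itself, and so does $R_{is}$ for $s\ge0$. If $M=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ maps $\cC$ into itself then $|c+dw|<|a+bw|$ for $|w|<1$. This gives $|b|\le|a|$ and $|c|+|d|\le2|a|$, so that $\|M\|\le3|a|$. For $v\in\cC$ and $0\le s\le1$ it follows that
\[
\|MR_{is}v\|\ge|a|(e^s-e^{-s})|v_1|\ge\tfrac16\,s\,\|MR_{is}\|\,\|v\| .
\]

Let $\tilde B:=B_\delta R_{i\delta\psi_\delta}$, fix a large number $K'$, and put $n:=\lceil K'\log(1/\delta)\rceil$. By the last inequality,
\[
m(x):=\inf_{v\in\cC}\frac{\|\tilde B^n(x)v\|}{\|v\|}\ge\tfrac16\,\delta\,\psi_\delta(x)\,\|\tilde B^n(x)\| .
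\]
Also $\frac1n\log m$ is bounded below independently of $x$ and $\delta$, since $\tilde B^{-1}$ is uniformly bounded. Following a vector of $\cC$ through consecutive blocks of length $n$ gives $L(\tilde B)\ge\frac1n\int\log m\,d\mu$.

For small $\delta$ we have $\sup\|\tilde B-A\|\le e^{-n/(2K')}$. Given $0<\lambda'<L(A)$, Lemma~\ref{le:typical}(c) shows that $\|\tilde B^n\|\ge e^{\lambda'n}$ on a set whose measure tends to one. Consequently $\liminf F_\delta(i\delta)\ge\lambda'-(K+1)/K'$. Letting $K'\to\infty$ and $\lambda'\to L(A)$ proves \eqref{eq:complex}.
\end{proof}

\begin{lemma}\label{le:countable}
Let $B$ be a cocycle and let $\psi\ge0$ be continuous. If $\psi$ is positive somewhere on the orbit of $y\in\Sigma$, then $y$ is a tangency of $BR_{t\psi}$ for at most countably many $t\in\R$.
\end{lemma}

\begin{proof}
It is enough to show that the parameters for which $y$ is a tangency with a given constant $C$ have no accumulation point. Suppose that such parameters $t'\ne t$ converge to $t$, and let $(v_j')_{j\in\Z}$ be the corresponding decaying orbits, with $\|v_0'\|=1$. Along a subsequence they converge termwise to an orbit $(v_j)$ for the parameter $t$, which satisfies the same bound. Writing $\psi_j:=\psi(T^jy)$ we have $v_{j+1}\wedge v_{j+1}'=v_j\wedge R_{(t'-t)\psi_j}v_j'$, so by telescoping
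\[
\sum_{j\in\Z}v_j\wedge\bigl(R_{(t'-t)\psi_j}-\mathrm{Id}\bigr)v_j'=0 .
\]
Divide by $t'-t$ and pass to the limit by dominated convergence. This yields $\sum_j\psi_j\|v_j\|^2=0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:prepare}}

We use two known facts. First, the Lyapunov exponents of a H\"older cocycle over a subshift of finite type, with respect to any ergodic measure, are limits of the exponents of periodic orbits \cite[Theorem 1.4]{Ka}. So we may fix $p=T^kp$ such that $A$ satisfies (P1). Second, a cocycle fails to be uniformly hyperbolic precisely when there are a point $y$ and a unit vector $v$ with $\|A^j(y)v\|\le1$ for all $j\in\Z$ \cite[Theorem 1.2]{DFLY}. Fix such $y\in\Sigma$ and $v$.

Let $\delta$ be small and put $n:=\lceil\delta^{-3}\rceil$. Since $\Sigma$ is mixing, there is $z\in\Sigma$ which agrees with $y$ on $[-n^2,n^2]$ and with $p$ outside $[-2n^2,2n^2]$. For $|j|\le n$, H\"older continuity gives $\|A^j(z)-A^j(y)\|\le C^ne^{-c(n^2-n)}$ with constants independent of $\delta$. Thus $\|A^j(z)v\|\le2$ for these $j$. Let $O\subset X$ be the closure of the orbit of $hz$.

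Choose a Lipschitz cocycle $A'$ which is locally constant on a neighbourhood of $O$ and satisfies
\[
\|A'-A\|_\alpha<\delta,\qquad\|(A')^j(z)v\|\le3\quad(|j|\le n).
\]
To obtain it, first approximate $A$ by a Lipschitz cocycle. Then compose with a map which collapses a small ball about each point of the orbit of $hp$ to its centre and is the identity outside the doubled balls. Only finitely many points of $O$, all of them isolated, lie outside the collapsed open balls. We treat these in the same way using much smaller balls. The collapsing maps can be chosen with bounded Lipschitz constants, so by interpolation the change is as small as we please in $C^\alpha$.

We next create the tangency. For $|\theta|\le\delta$ the cocycle $A'R_\theta$ satisfies (P1) and (P2). Let $u_\theta$ and $s_\theta$ be the expanding and contracting eigendirections of $P_\theta:=(A'R_\theta)^k(p)$. They are the uniform limits of $P_\theta^mu_0$ and $P_\theta^{-m}s_0$, so the argument of $u_\theta$ is non-decreasing in $\theta$ and that of $s_\theta$ is non-increasing. Take a multiple $q>n$ of $k$ such that $A'(T^jz)=A'(T^jp)$ for $|j|\ge q$, and consider the direction
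\[
(A'R_\theta)^{2q}(T^{-q}z)\,u_\theta .
\]
Every factor in this expression is monotone in $\theta$, and Lemma~\ref{le:access} applies to the factors with indices $|j|\le n$. The direction therefore turns anticlockwise through at least $\pi$, and so it equals $s_\theta$ for some $|\theta|\le\delta$. For this $\theta$ the cocycle $B_\delta:=A'R_\theta$ satisfies (P3).

We claim that there is $K$, independent of $\delta$, such that
\begin{equation}\label{eq:thin}
\mu\{\dist(\cdot,O)<2\delta^K\}\to0\qquad\text{as }\delta\to0 .
\end{equation}
Put $a:=\lceil4c_0^{-1}\log(1/\delta)\rceil$. The sequences in the orbit closure of $z$ display at most $4n^2+2a+k+1=O(\delta^{-6})$ different words on $[-a,a]$. By (G2) the corresponding cylinders have total measure $O(\delta^2)$. With probability tending to one, therefore, $x$ lies in none of them and contains the word $W$ within both $(a,2a]$ and $[-2a,-a)$. Lemma~\ref{le:coding}, with any fixed $\chi'>\chi$, then gives $\dist(hx,O)\ge ce^{-2\chi'a}$. This proves \eqref{eq:thin}.

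Define $\psi_\delta:=\min\{1,\max\{0,\dist(\cdot,O)-\delta^K\}\}$. This function is $1$-Lipschitz and vanishes near $O$. For $|t|\le1$ the Lipschitz cocycle $B_\delta R_{t\psi_\delta}$ therefore satisfies (P1)--(P3), and its distance from $A$ in $C^\alpha$ is $O(\delta+|t|)$.

For almost every $x$ the orbits of $x^+$ and $x^-$, when these belong to $\Sigma$, are dense and so meet the nonempty open set $\{\psi_\delta>0\}$. The set of pairs $(t,x)$ for which $x^+$ or $x^-$ is a tangency is an $F_\sigma$. By Lemma~\ref{le:countable} and Fubini's theorem, (P4) holds for almost every $t$. Finally, given $\epsilon>0$, Lemma~\ref{le:restore} and \eqref{eq:thin} show that for small $\delta$ the exponent exceeds $\lambda$ for a set of $t\in[-\epsilon,\epsilon]$ of positive measure. We have found $\lambda$-prepared cocycles at distance $O(\delta+\epsilon)$ from $A$. \qed

\section{Destruction of the exponent}\label{se:destroy}

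\subsection{Outline}

Theorem~\ref{th:main} follows by choosing $\lambda$ with $\alpha\chi/2<\lambda<L(A)$ and combining Proposition~\ref{pr:prepare} with the next statement.

\begin{proposition}\label{pr:destroy}
Let $B$ be $\lambda$-prepared, where $2\lambda>\alpha\chi$. Then every neighbourhood of $B$ in $\cH^\alpha$ contains cocycles with arbitrarily small exponent.
\end{proposition}

We perturb $B$ only on a long cylinder around $z$. At most visits to this cylinder, the direction expanded since the previous visit is exponentially close to the direction which will be contracted until the next one. We close the gap by a shear. The products between consecutive visits then become antidiagonal in suitable bases, so the excursions contribute to the growth with alternating signs. Since the visits obey a Poisson law, these contributions almost cancel.

\subsection{Setup}

Let $p,k,z,r_0$ be as in Definition~\ref{de:prepared}, and enlarge $r_0$ to a multiple of $k$. Property (P2) then holds with $p$ in place of $z$ as well. After conjugating $B$ by a constant rotation we may assume that the decaying vector at $z$ is $e_1=(1,0)$. Fix $\beta\in(\alpha,1)$ and $\chi'>\chi$ such that
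\begin{equation}\label{eq:beta}
\beta\chi'<2\lambda .
\end{equation}
The sets $\Lambda_C^\pm$ now refer to $B$. In what follows $r$ tends to infinity through multiples of $k$, and
\[
Z_r:=\{x\in\Sigma\colon x_i=z_i\text{ for }|i|\le r\},\qquad n_r:=\lfloor1/\nu(Z_r)\rfloor .
\]

\begin{lemma}\label{le:density}
For every $\epsilon>0$ there is $C$ with the following property. Let $Y_r$ be the set of all $x\in Z_r\cap\Lambda_C^+\cap\Lambda_C^-$ such that
\begin{equation}\label{eq:separation}
d(x,y)\ge C^{-1}e^{-\chi'a}\quad\text{whenever $a\ge r$ and $y$ differs from $x$ somewhere on $[-a,a]$.}
\end{equation}
Then $\nu(Y_r)\ge(1-\epsilon)\nu(Z_r)$ for all large $r$.
\end{lemma}

\begin{proof}
Let $x$ satisfy the conclusions of Lemma~\ref{le:typical}(b) and of (P4), with $x^+\in\Sigma$. We claim that for some $N$, depending on $x$,
\begin{equation}\label{eq:graft}
r\ge N,\quad y\in Z_r,\quad y_{r+i}=x_i\text{ for all }i\ge1\quad\Longrightarrow\quad y\in\Lambda_N^+ .
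\end{equation}
Put $P:=B^k(p)$, and let $\rho>e^{\lambda k}$ be its spectral radius. We have $B(T^{-j}x^+)=B(T^{-j}p)$ for $j\ge r_0$. Since $x^+$ is not a tangency, the vector $B^{-r_0}(x^+)v^+(x^+)$ does not lie in the expanding eigendirection of $P$.

The points $T^ry$ in \eqref{eq:graft} all lie in one set $\Lambda^+_{C_1}$, and they converge to $x^+$ as $r\to\infty$, uniformly in $y$. For large $r$ the vector $w:=B^{-r_0}(T^ry)v^+(T^ry)$ therefore makes an angle with the expanding eigendirection which is bounded below. Hence $\|P^{-m}w\|/\rho^m$ is bounded above and below by positive constants which do not depend on $m\ge0$, $r$ or $y$. By (P2) there is a fixed multiple $j_0$ of $k$ such that $B(T^jy)=B(T^jp)$ for $j_0\le j\le r-r_0$. So the orbit of vectors over $y$ which passes through $w$ at time $r-r_0$ contracts at rate $\lambda$, up to a uniform constant, between the times $j_0$ and $r-r_0$. It does the same after time $r$. Only $j_0+r_0$ steps remain, and \eqref{eq:graft} follows.

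Let $E_N$ be the set of $x$ with $x^+\in\Sigma$ for which \eqref{eq:graft} fails. These sets are open, depend only on the coordinates $i\ge1$, and decrease to a null set. For large $r\ge N$ we have $Z_r\setminus\Lambda_N^+\subseteq Z_r\cap T^{-r}E_N$, so (G1) gives
\[
\nu(Z_r\setminus\Lambda_N^+)\le(1+C_0)\,\nu(E_N)\,\nu(Z_r).
\]
This is less than $\frac\epsilon3\nu(Z_r)$ if $N$ is large. The set $\Lambda_N^-$ is treated by reversing time.

It remains to arrange \eqref{eq:separation}. Choose $\eta>0$ with $\chi'/(1+\eta)>\chi$. By the ergodic theorem, for almost every $x$ there is $N$ such that $W$ occurs in $x$ within $(m,(1+\eta)m+N]$ for every $m\ge0$. The corresponding statement holds in the past. Use (G1) as above. If $N$ is large then, for every $r$, all points of $Z_r$ outside a subset of measure $\frac\epsilon3\nu(Z_r)$ contain $W$ within both $(a,b]$ and $[-b,-a)$ for every $a\ge r$, where $b=(1+\eta)a+N$. For these points \eqref{eq:separation} follows from Lemma~\ref{le:coding}, applied with $\chi'/(1+\eta)$ in place of $\chi'$.
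\end{proof}

Let $N_m(x):=\#\{0\le j<m\colon T^jx\in Z_r\}$. Limit laws of the following kind are classical (see e.g.\ \cite{Pi}), and we include the short proof for our particular cylinders.

\begin{lemma}\label{le:poisson}
As $r\to\infty$ we have $\sum_{g=1}^{r^2}\nu(Z_r\cap T^{-g}Z_r)=o(\nu(Z_r))$. For each $t>0$ the distribution of $N_{\lfloor tn_r\rfloor}$ converges to the Poisson distribution with mean $t$.
\end{lemma}

\begin{proof}
Put $q_g:=0$ if $Z_r\cap T^{-g}Z_r$ is empty. Otherwise put $q_g:=(1+C_0)C_0e^{-c_0g}$ if $g\le2r$, and $q_g:=(1+C_0)\nu(Z_r)$ if $g>2r$. By (G1) and (G2), for $j_1<\dots<j_m$,
\[
\nu\Bigl(\bigcap_{i=1}^mT^{-j_i}Z_r\Bigr)\le\nu(Z_r)\prod_{i=1}^{m-1}q_{j_{i+1}-j_i}.
\]
Since $z$ is not periodic, for each fixed $g\geq1$ we have $q_g=0$ when $r$ is large. Also $r^2\nu(Z_r)\to0$. Hence $\sum_{g\le r^2}q_g\to0$, which proves the first assertion, and $\sum_{g\le tn_r}q_g$ is bounded.

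The mean of $\binom{N_{\lfloor tn_r\rfloor}}m$ is the sum of the above measures over $0\le j_1<\dots<j_m<\lfloor tn_r\rfloor$. The tuples with some gap at most $r^2$ contribute $o(1)$ in total. There are $(1+o(1))(tn_r)^m/m!$ other tuples, and by (G1) each contributes $(1+o(1))\nu(Z_r)^m$. So the mean tends to $t^m/m!$, and the method of moments completes the proof.
\end{proof}

\subsection{The proof}

Fix an integer $K\ge3$, and apply Lemma~\ref{le:density} with $\epsilon:=K^{-2}$. We write $\lesssim$ for an inequality which holds for large $r$ up to a factor which may depend on $B$ and $K$, but not on $r$ or on the points involved.

Let $\tau^+(x)$ and $\tau^-(x)$ be the first return times of $x\in Z_r$ to $Z_r$ under $T$ and $T^{-1}$. Let $G_r$ be the set of $x\in Y_r$ such that both return times are finite and exceed $r^2$, and both return points lie in $Y_r$. The first return map preserves $\nu$ on $Z_r$, so the two preceding lemmas give
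\begin{equation}\label{eq:good}
\nu(Z_r\setminus G_r)\le4K^{-2}\nu(Z_r)
\end{equation}
for large $r$. For $x\in G_r$ let $s^\pm(x)$ be the slope of the line which is mapped by $B^{\pm\tau^\pm(x)}(x)$ onto the vertical axis $\R e_2$.

\begin{lemma}\label{le:slopes}
For $x,y\in G_r$ we have $|s^\pm(x)|\lesssim e^{-2\lambda r}$ and $|s^\pm(x)-s^\pm(y)|\lesssim d(x,y)^\beta$. Moreover
\begin{equation}\label{eq:decay}
\bigl\|B^{\pm j}(x)(1,s^\pm(x))\bigr\|\lesssim e^{-\lambda j}\qquad\text{for }0\le j\le\tau^\pm(x).
\end{equation}
\end{lemma}

\begin{proof}
If $x\in Y_r$ then $B^{\pm(r-r_0)}(x)=B^{\pm(r-r_0)}(z)$ by (P2). This matrix preserves area, and it maps both $v^\pm(x)$ and $e_1$ to vectors of length $\lesssim e^{-\lambda r}$. Hence
\begin{equation}\label{eq:horizontal}
|v^\pm(x)\wedge e_1|\lesssim e^{-2\lambda r}\qquad(x\in Y_r).
\end{equation}
We treat $s^+$, the case of $s^-$ being symmetric. Let $x\in G_r$, $\tau:=\tau^+(x)$ and $x':=T^\tau x\in Y_r$. Define
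\[
\xi_j:=B^j(x)v^+(x)-c\,B^{j-\tau}(x')v^-(x'),\qquad c:=\frac{B^\tau(x)v^+(x)\wedge e_2}{v^-(x')\wedge e_2}.
\]
Then $\xi_j=B^j(x)\xi_0$, and $\xi_\tau$ is vertical. By \eqref{eq:horizontal} we have $|c|\lesssim e^{-\lambda\tau}$. So $\|\xi_j\|\lesssim e^{-\lambda j}$ for $0\le j\le\tau$, and $\|\xi_0-v^+(x)\|\lesssim e^{-2\lambda\tau}$. Thus $\xi_0$ has length close to one and slope $s^+(x)$. Together with \eqref{eq:horizontal} this proves the bound on $s^+(x)$ and \eqref{eq:decay}.

Now let $x,y\in G_r$ and $m:=\min\{\tau^+(x),\tau^+(y)\}$. Write $w_j:=B^j(x)(1,s^+(x))$ and $w_j':=B^j(y)(1,s^+(y))$. By \eqref{eq:wronskian},
\[
|s^+(x)-s^+(y)|=|w_0\wedge w_0'|\le|w_m\wedge w_m'|+\sum_{j=0}^{m-1}\|B(T^jx)-B(T^jy)\|\,\|w_j\|\,\|w_{j+1}'\| .
\]
The cocycle $B$ is $\beta$-H\"older, so by \eqref{eq:expansion}, \eqref{eq:decay} and \eqref{eq:beta} the sum is
\[
\lesssim\sum_{j\ge0}e^{(\beta\chi'-2\lambda)j}d(x,y)^\beta\lesssim d(x,y)^\beta .
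\]
If $\tau^+(x)=\tau^+(y)$ then $w_m$ and $w_m'$ are both vertical, and the remaining term is zero. Otherwise exactly one of $T^mx$ and $T^my$ lies in $Z_r$, so $x$ and $y$ differ somewhere on $[-(m+r),m+r]$. Since $m>r^2$, we obtain from \eqref{eq:decay}, \eqref{eq:beta} and \eqref{eq:separation} that
\[
|w_m\wedge w_m'|\lesssim e^{-2\lambda m}\lesssim e^{-\beta\chi'(m+r)}\lesssim d(x,y)^\beta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:destroy}]
Define $\gamma_r:=s^+-s^-$ on $G_r$ and $\gamma_r:=0$ on $\Sigma\setminus Z_r$. If $x\in G_r$ and $y\notin Z_r$ then \eqref{eq:separation} and \eqref{eq:beta} give $|\gamma_r(x)|\lesssim e^{-2\lambda r}\lesssim d(x,y)^\beta$. By this and Lemma~\ref{le:slopes}, $\gamma_r$ is $\beta$-H\"older on its domain with a constant $C_2$ independent of $r$. Extend it by the formula $x\mapsto\inf_y(\gamma_r(y)+C_2d(x,y)^\beta)$, and truncate the extension so that its supremum norm does not increase. We obtain a function on $X$ with $\beta$-H\"older constant at most $C_2$ and with $\sup|\gamma_r|\lesssim e^{-2\lambda r}$. Put
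\[
B_r:=B\begin{pmatrix}1&0\\ \gamma_r&1\end{pmatrix}.
\]
Then $B_r\in\cH^\alpha$, and $\|B_r-B\|_\alpha\to0$ by interpolation. Let $M:=1+\sup\log\|B\|$, which bounds both $L(B)$ and, for large $r$, $\sup\log\|B_r\|$.

Write $n:=n_r$. Let $t_1<\dots<t_m$ be the times in $[0,Kn)$ at which the orbit of $x$ visits $Z_r$, and define
\[
H(x):=t_1+(Kn-t_m),\qquad S(x):=\Bigl|\sum_{j=1}^{Kn}(-1)^{N_j(x)}\Bigr| .
\]
If there are no visits we put $H(x):=2Kn$. Since $N_j=i$ for $t_i<j\le t_{i+1}$, we have
\begin{equation}\label{eq:alternating}
\Bigl|\sum_{i=1}^{m-1}(-1)^i(t_{i+1}-t_i)\Bigr|\le S+H .
\end{equation}

Suppose that all of the points $T^{t_i}x$ lie in $G_r$. By \eqref{eq:good} this excludes a set of $x$ of measure at most $4/K$. Put $f_i:=(1,s^-(T^{t_i}x))$. At time $t_i$ the shear fixes $e_2$ and sends $f_i$ to $(1,s^+(T^{t_i}x))$, and no further perturbation acts before time $t_{i+1}$. By the definition of $s^\pm$, the product $B_r^{t_{i+1}-t_i}(T^{t_i}x)$ therefore sends $f_i$ to a multiple of $e_2$, and $e_2$ to a multiple of $f_{i+1}$. With respect to the bases $(f_i,e_2)$ and $(f_{i+1},e_2)$ its matrix has the form
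\[
\begin{pmatrix}0&b_i\\-1/b_i&0\end{pmatrix},
\]
and $|b_i|>1$ by \eqref{eq:decay}. The bases are close to the standard one and the shears are close to the identity, so
\[
\bigl|\log|b_i|-(t_{i+1}-t_i)L(B)\bigr|\le\Delta_{Kn}(x)+1,
\]
where $\Delta$ is the quantity of Lemma~\ref{le:typical}(a) for $B$. The product of these antidiagonal matrices has norm $\exp\bigl|\sum_i(-1)^i\log|b_i|\bigr|$. Using \eqref{eq:alternating}, and the bound $M$ for each step before $t_1$ and from $t_m$ onwards, we obtain
\[
\log\|B_r^{Kn}(x)\|\le M(S+2H)+(m+1)\bigl(\Delta_{Kn}(x)+1\bigr).
\]
This also holds when there are no visits. The mean of $m$ is at most $K$, and $\Delta_{Kn}/n\to0$ almost everywhere. So the last term is at most $n$ outside a set of measure $o(1)$. On the excluded sets we use the trivial bound $MKn$. By \eqref{eq:L} it follows that
\begin{equation}\label{eq:almost}
L(B_r)\le\frac M{Kn}\int(S+2H)\,d\nu+\frac{1+4M}K+o(1).
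\end{equation}

By invariance of $\nu$, Lemma~\ref{le:poisson} and dominated convergence,
\[
\frac1n\int H\,d\nu\le\frac2n\sum_{j=0}^{Kn}\nu\{N_j=0\}\longrightarrow2\int_0^Ke^{-t}\,dt\le2 .
\]
If $N$ is Poisson with mean $t$ then $(-1)^N$ has mean $e^{-2t}$. Since $N_{j+g}-N_j=N_g\circ T^j$, we find in the same way that
\[
\frac1{n^2}\int S^2\,d\nu\le\frac{2K}n\sum_{g=0}^{Kn-1}\Bigl|\int(-1)^{N_g}\,d\nu\Bigr|\longrightarrow2K\int_0^Ke^{-2t}\,dt\le K .
\]
Substituting these estimates into \eqref{eq:almost} gives
\[
\limsup_{r\to\infty}L(B_r)\le\frac M{\sqrt K}+\frac{8M+1}K .
\]
Since $M$ does not depend on $K$, and $K$ is arbitrary, this proves the proposition and with it Theorem~\ref{th:main}.
\end{proof}

\section{Robustly large exponents in the full H\"older space}\label{se:rough}

We now prove Theorem~\ref{th:rough}. The argument is a symbolic version of the monotonicity method of L.-S.~Young \cite{Yo}; see \cite{Ch} for related bounds for Schr\"odinger cocycles.

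Let $\sigma>1$, $D:=\diag(\sigma,\sigma^{-1})$ and $\phi(x):=\pi\sum_{i\ge1}3^{-i}x_i$. Since $\alpha\chi=\log3$, the function $\phi$ is $\alpha$-H\"older. Consider the open set of cocycles $B=DE$ with $E$ close to $R_\phi$ in $C^\alpha$. At the fixed point $\ldots111\ldots$ the matrix $DR_\phi$ has trace zero, so if the set is small enough then none of its elements is uniformly hyperbolic.

Let $\hat D$ be a lift of the action of $D$ on directions, and let $\hat E_x$ be the lift for $E(x)$ which is close to translation by $\phi(x)$. For $k\ge1$ write $x\prec_ky$ if $x_i=y_i$ for all $i<k$ and $x_k<y_k$. In this case $d(x,y)^\alpha=3^{-k}$ and $\frac\pi23^{-k}\le\phi(y)-\phi(x)\le\frac{3\pi}23^{-k}$. If $E$ is close enough to $R_\phi$ we therefore have
\[
3^{-k}\le\hat E_y-\hat E_x\le2 .
\]
Define $g_0(x):=\hat E_x(0)$ and $g_n(x):=\hat E_x\hat Dg_{n-1}(T^{-1}x)$, so that $g_n(x)$ is an argument of the direction $E(x)B^n(T^{-n}x)e_1$. If $x\prec_ky$ then $T^{-1}x\prec_{k+1}T^{-1}y$, and by induction
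\begin{equation}\label{eq:monotone}
g_n(y)\ge g_n(x)+3^{-k}.
\end{equation}

By a \emph{leaf} we mean a set obtained by fixing all coordinates $i\le0$. Let $V_n(x)$ be the oscillation of $g_n$ on the leaf of $x$. The image of a leaf under $T^{-1}$ is one of the two halves of another leaf. By \eqref{eq:monotone} the oscillations of $g_{n-1}$ on these two halves add up to at most its oscillation on the whole leaf. A lift of a fixed matrix lengthens an interval by at most $\pi$, and the dependence of $\hat E_x$ on $x$ adds at most $2$. Hence
\[
\int V_n\,d\mu\le\frac12\int V_{n-1}\,d\mu+\pi+2 ,
\]
and since $V_0\le2$ we obtain $\int V_n\,d\mu\le11$ for all $n$.

Again by \eqref{eq:monotone}, the part of a leaf on which $g_n$ lies in a given open interval of length $3^{-k}$ has conditional measure at most $2^{-k}$. It follows that
\[
\mu\bigl\{\dist(g_n,\tfrac\pi2+\pi\Z)<\tfrac12\,3^{-k}\bigr\}\le2^{-k}\int(V_n+2)\,d\mu\le13\cdot2^{-k}.
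\]
So $\int\log|\cos g_n|\,d\mu\ge-C_3$ for an absolute constant $C_3$. We may assume that $\|E^{-1}\|\le2$, and then
\[
\|B^{n+1}(x)e_1\|\ge\tfrac12\,\sigma\,|\cos g_n(T^nx)|\,\|B^n(x)e_1\| .
\]
Thus $L(B)\ge\log(\sigma/2)-C_3$, and it remains only to take $\sigma$ large. \qed

\section{Open questions and directions for future research}\label{se:future}

\subsection{At and below the threshold}

Corollary~\ref{co:random} leaves out the single value $\alpha\chi=2L(A)$, at which \eqref{eq:beta} cannot be arranged. For reducible cocycles there is a larger gap. Example~\ref{ex:diagonal} with $\sigma$ large and $p$ near $\frac12$ shows that they can be points of discontinuity even when $2L(A)<\alpha\chi$, so Theorem~\ref{th:main} has no unconditional converse.

\begin{question}
Which reducible cocycles with $2L(A)\le\alpha\chi$ are points of continuity in $C^\alpha$? What happens for irreducible cocycles when equality holds?
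\end{question}

\subsection{Non-conformal bases}

For an Anosov diffeomorphism our constant $\chi$ is the fastest rate of expansion or contraction along any orbit. We have shown it to be optimal only over shifts. It would be interesting to express the true threshold in terms of the Lyapunov spectrum of $(T,\mu)$.

\subsection{Higher dimensions}

The construction in \S\ref{se:tangency} depends on the order structure of the projective line, and we do not know what should replace it for larger matrices.

\begin{question}
For a generic little $\alpha$-H\"older $\SL_d(\R)$-cocycle over a subshift of finite type, does every gap greater than $\alpha\chi$ between consecutive Lyapunov exponents come from a dominated splitting?
\end{question}

\begin{thebibliography}{99}

\bibitem{Av} A. Avila, Density of positive Lyapunov exponents for $\SL(2,\R)$-cocycles, \emph{J. Amer. Math. Soc.} 24 (2011).

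\bibitem{ABD} A. Avila, J. Bochi and D. Damanik, Opening gaps in the spectrum of strictly ergodic Schr\"odinger operators, \emph{J. Eur. Math. Soc.} 14 (2012).

\bibitem{ABY} A. Avila, J. Bochi and J.-C. Yoccoz, Uniformly hyperbolic finite-valued $\SL(2,\R)$-cocycles, \emph{Comment. Math. Helv.} 85 (2010).

\bibitem{BBB} L. Backes, A. Brown and C. Butler, Continuity of Lyapunov exponents for cocycles with invariant holonomies, \emph{J. Mod. Dyn.} 12 (2018).

\bibitem{BD} J. Bezerra and P. Duarte, Upper bound on the regularity of the Lyapunov exponent for random products of matrices, \emph{Comm. Math. Phys.} 403 (2023).

\bibitem{Bo} J. Bochi, Genericity of zero Lyapunov exponents, \emph{Ergodic Theory Dynam. Systems} 22 (2002).

\bibitem{BM} J. Bochi and I. D. Morris, Continuity properties of the lower spectral radius, \emph{Proc. London Math. Soc.} 110 (2015).

\bibitem{BV} C. Bocker-Neto and M. Viana, Continuity of Lyapunov exponents for random two-dimensional matrices, \emph{Ergodic Theory Dynam. Systems} 37 (2017).

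\bibitem{Bow} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{Bu1} C. Butler, Discontinuity of Lyapunov exponents near fiber bunched cocycles, \emph{Ergodic Theory Dynam. Systems} 38 (2018); arXiv:1509.04122.

\bibitem{Bu2} C. Butler, Continuity of Lyapunov exponents in all H\"older topologies for irreducible cocycles, preprint, arXiv:1909.08767.

\bibitem{Ch} N. Chiem, Uniform positivity of Lyapunov exponents for anti H\"older potentials, preprint, arXiv:2606.10033.

\bibitem{DFLY} D. Damanik, J. Fillman, M. Lukic and W. Yessen, Characterizations of uniform hyperbolicity and spectra of CMV matrices, \emph{Discrete Contin. Dyn. Syst. Ser. S} 9 (2016).

\bibitem{FM} C. Freijo and K. Marin, Continuity of Lyapunov exponents for non-uniformly fiber-bunched cocycles, \emph{Ergodic Theory Dynam. Systems} 41 (2021); arXiv:1910.14102.

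\bibitem{He} M. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, \emph{Comment. Math. Helv.} 58 (1983).

\bibitem{Ka} B. Kalinin, Liv\v{s}ic theorem for matrix cocycles, \emph{Ann. of Math.} 173 (2011).

\bibitem{Kn} O. Knill, The upper Lyapunov exponent of $\SL(2,\R)$ cocycles: discontinuity and the problem of positivity, in \emph{Lyapunov exponents}, Lecture Notes in Math. 1486, Springer, 1991.

\bibitem{MS} E. Mamani and R. Saraiva, Discontinuity of Lyapunov exponents for $\SL(2,\R)$ valued cocycles, arXiv:2407.20310.

\bibitem{Pi} B. Pitskel, Poisson limit law for Markov chains, \emph{Ergodic Theory Dynam. Systems} 11 (1991).

\bibitem{Sa} R. Saraiva, Discontinuity example for the Lyapunov exponents on the boundary of the uniformly hyperbolic set, preprint, arXiv:2604.09878.

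\bibitem{ST} B. Simon and M. Taylor, Harmonic analysis on $\SL(2,\R)$ and smoothness of the density of states in the one-dimensional Anderson model, \emph{Comm. Math. Phys.} 101 (1985).

\bibitem{Vi} M. Viana, Almost all cocycles over any hyperbolic system have nonvanishing Lyapunov exponents, \emph{Ann. of Math.} 167 (2008).

\bibitem{WY} Y. Wang and J. You, Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles, \emph{Duke Math. J.} 162 (2013).

\bibitem{Yo} L.-S. Young, Some open sets of nonuniformly hyperbolic cocycles, \emph{Ergodic Theory Dynam. Systems} 13 (1993).

\end{thebibliography}

\end{document}
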